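\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\def\cc{\mathbb C}
\def\zz{\mathbb Z}
\def\mm{\mathbb M}
\def\mcn{\mathcal N}
\def\mco{\mathcal O}
\def\mck{\mathcal K}
\def\gm{\mathfrak m}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\rk{\operatorname{rk}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On focusing of rays and periodic billiard orbits\\ in symmetric spaces of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that {\it in a real, complex, quaternionic or octonionic hyperbolic space no finite system of smooth mirrors forms a sharp real image of a hypersurface}, even if sharpness is required only for a set of rays of positive measure. This solves the problem of the measure of periodic orbits for hyperbolic billiards, in all periods and dimensions: in every piecewise smooth domain of a negatively curved locally symmetric manifold they have measure zero. Consequently, Weyl's two-term asymptotics holds in all compact smooth domains of these manifolds. In spheres and projective spaces, where sharp images do exist, we show that the corresponding lengths are multiples of $\pi$ and $2\pi$ respectively. The proof complexifies the mirrors and degenerates the rays to isotropic ones.
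\end{abstract}

\tableofcontents

\section{Introduction}

By a theorem of V.Ya.Ivrii \cite{Iv}, the spectrum of the Laplacian on a compact Riemannian manifold with smooth boundary obeys Weyl's two-term law, provided that {\it the periodic billiard orbits have measure zero}. Ivrii conjectured that Euclidean domains always satisfy this condition. Its validity depends on the ambient geometry: in an octant of the round sphere all billiard orbits are periodic. This leads to the following problem, see \cite{BKNZ}.

\medskip
{\bf Problem.} {\it Do the periodic orbits have measure zero in every billiard in a hyperbolic space? On a sphere, what lengths can a positive measure set of periodic orbits have?}
\medskip

For triangular orbits in dimension two the answer is known. V.Blumen, K.Y.Kim, J.Nance and V.Zharnitsky \cite{BKNZ} proved that they have measure zero in the hyperbolic plane. They also reproved a theorem of Yu.Baryshnikov, by which on the unit sphere positive measure requires the perimeter to be an odd multiple of $\pi$. C.Fierobe \cite{Fi} studied open sets of triangular orbits in the wider class of projective billiards, in every dimension. In the latter class open sets of periodic orbits occur in all periods $k\geq3$, as was recently shown by J.L.Gonz\'alez \cite{Go}. For Euclidean orbits of periods three and four see \cite{Ry,Vo} and \cite{GK}; for generic and for convex analytic boundaries see \cite{PS} and \cite{SV}. We know of no published answer to the Problem for arbitrary smooth mirrors in a period greater than three.

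In the present paper we answer the first question affirmatively, for all periods and dimensions, and show that the lengths in the second one are multiples of $\pi$. We do this in all symmetric spaces of rank one. Closedness of the orbits turns out to be irrelevant: it suffices that the mirrors map one hypersurface sharply onto another, in the sense of geometric optics.

The method comes from A.Glutsyuk's classification of 4-reflective complex planar billiards \cite{Gl}. There smooth mirrors are replaced by holomorphic ones, and the conclusions are drawn from degenerate complex orbits. To produce such orbits for transcendental mirrors, the given family of orbits is replaced by its closure in a space that is algebraic in the unknown mirrors. We give a field-theoretic version of this construction, which can be iterated over any number of reflections. The degenerate orbits that we use are the isotropic ones. They were applied to algebraic planar billiards of odd period in \cite{odd}, and their use in optics goes back to F.Klein \cite{Kl}.

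\subsection{Main results: lengths of focusing rays}

\begin{convention}
Smooth means $C^\infty$. By $\mm$ we denote a simply connected Riemannian symmetric space of rank one and dimension $n\geq2$. In the compact case we scale it so that its prime closed geodesics have length $2\pi$, and we count the projective lines as spheres. The hyperbolic spaces are scaled as the duals of the compact ones. Set
$$\Lambda=\begin{cases}\{0\},&\text{if $\mm$ is a hyperbolic space over $\mathbb R$, $\cc$, $\mathbb H$ or $\mathbb O$;}\\
\pi\zz,&\text{if $\mm$ is a sphere;}\\
2\pi\zz,&\text{if $\mm$ is a projective space over $\cc$, $\mathbb H$ or $\mathbb O$.}\end{cases}$$
\end{convention}

\begin{definition}\label{dray}
Let $S_0,\dots,S_k\subset\mm$, $k\geq1$, be smooth hypersurfaces. A {\it ray} of this system is a collection of points $x_j\in S_j$, unit vectors $v_j\in T_{x_j}\mm$ transverse to $S_j$, and real numbers $l_1,\dots,l_k$, with the following property. For $j=1,\dots,k$ the geodesic with initial velocity $v_{j-1}$ is at $x_j$ at time $l_j$, and its velocity $w_j$ at that time is symmetric to $v_j$ with respect to $T_{x_j}S_j$. The {\it length} of the ray is $L=l_1+\dots+l_k$.

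By transversality, the rays form a $(2n-2)$-dimensional manifold with local coordinates $(x_0,v_0)$. A ray is {\it focusing}, if $\partial x_k/\partial v_0=0$ at it.
\end{definition}

Thus, $S_0$ is the source, $S_k$ is the screen, and the other $S_j$ are mirrors. Negative $l_j$ are allowed; they correspond to virtual images.

\begin{theorem}\label{tmain}
In every system of smooth hypersurfaces in $\mm$, the focusing rays with $L\notin\Lambda$ form a set of measure zero in the manifold of rays.
\end{theorem}

\begin{remark}
There are open sets of focusing rays with $L=0$ (the virtual image in a totally geodesic mirror), with $L=\pi$ on the sphere (the antipodal image), and with $L=2\pi$ in a projective space.
\end{remark}

Below we consider only those billiard trajectories that have finitely many reflections in finite time, all of them transverse and at smooth points of the boundary. Recall that every negatively curved locally symmetric manifold is, up to scale, locally isometric to one of the hyperbolic spaces.

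\begin{theorem}\label{tneg}
Let $\Omega$ be a domain with piecewise smooth boundary in a negatively curved locally symmetric manifold.

1) Let $S$, $S'$ be smooth hypersurfaces, each lying in $\Omega$ or in the smooth part of $\partial\Omega$. Then for almost every $x\in S$ and every $y\in S'$, the directions at $x$ whose billiard trajectories arrive at $y$ in positive time, transversely to $S'$, form a set of measure zero.

2) The periodic points of the billiard flow in $\Omega$ have measure zero.
\end{theorem}

\begin{corollary}\label{cweyl}
Let in addition $\overline\Omega$ be compact with smooth boundary. Let $N(\tau)$ be the number of eigenvalues of the Laplacian in $\Omega$ not exceeding $\tau^2$, and let $\omega_m$ be the volume of the unit ball in $\mathbb R^m$. Then
$$N(\tau)=\frac{\omega_n\operatorname{Vol}(\Omega)}{(2\pi)^n}\,\tau^n\mp\frac{\omega_{n-1}\operatorname{Vol}(\partial\Omega)}{4(2\pi)^{n-1}}\,\tau^{n-1}+o(\tau^{n-1}),$$
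with the minus sign for the Dirichlet condition and the plus sign for the Neumann one.
\end{corollary}

\begin{theorem}\label{tpos}
Let $\Omega$ be a domain with piecewise smooth boundary in a manifold locally isometric to a compact space $\mm$. Then the points of the billiard flow that have a period outside $\Lambda$ form a set of measure zero.
\end{theorem}

As one more application, we show that hyperbolic spaces contain no body invisible for a positive measure set of rays (Theorem \ref{tinv}).

\subsection{The plan of the proof of Theorem \ref{tmain}}

The space $\mm$ is a real form of a complex affine variety $X$. The geodesic flow of $X$ is algebraic in $\la=e^{i\theta}$, where $\theta$ is the complex length. We deduce Theorem \ref{tmain} from its complex analytic version, Theorem \ref{tcomplex}: {\it if the product $\la_1\cdots\la_k$ depends only on the starting point of the ray, then it equals $\pm1$}.

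An isotropic segment with finite endpoints has $\la=\pm1$. Hence, it would suffice to degenerate a ray so that its edges become isotropic, its starting point stays generic, and no vertex escapes to infinity. However, the mirrors are only germs, and we know nothing about their analytic extension. Therefore, we carry out the degeneration by means of a valuation on the field generated by the jets of the mirrors.

Step 1 (Section 3). We add the mirrors one at a time and prove a dichotomy. Either the new mirror is algebraic over the previous data, or it is algebraically as independent of them as possible. The proof uses that a function rational along an open set of geodesics is algebraic.

Step 2 (Subsection 4.1). We show that, for a valuation compatible with differentiation, a generic isotropic edge meets the next mirror at a finite generic point and is reflected to a generic isotropic edge. Here we use the curvature: the endpoints of isotropic geodesics fill a whole hypersurface at infinity.

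Step 3 (Subsections 4.2, 4.3). Using the dichotomy, we extend the valuation to the next mirror, keeping it compatible with differentiation. Theorem \ref{tcomplex} follows by induction.

Step 4 (Subsection 5.1). We reduce the smooth case to the analytic one by taking Taylor series at a density point.

\section{Preliminaries}

\subsection{Complexification of symmetric spaces of rank one}

Every compact space $\mm$ has an equivariant isometric embedding into a Euclidean space $\mathbb R^N$ under which all geodesics become circles of radius one \cite{Tai,Sa}. For the sphere it is the usual one. A projective space is embedded as the set of rank one projectors in the Jordan algebra of Hermitian matrices. Let $\ip\cdot\cdot$ be the complex-bilinear extension of the scalar product to $\cc^N$. Let $G$ be the complexification of the identity component of the isometry group of $\mm$, acting linearly on $\cc^N$. Set $X=G\mm\subset\cc^N$. We use the following standard facts.

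\medskip
(X1) $X$ is a smooth irreducible closed algebraic subvariety of dimension $n$, and $\ip\cdot\cdot$ is non-degenerate on its tangent spaces. {\it The set $X_\infty\subset\mathbb P(\cc^N)$ of its points at infinity is a single $G$-orbit of dimension $n-1$}, see \cite{Ak}. Namely, for $\mm=S^n$, $\mathbb{CP}^m$, $\mathbb{HP}^m$, $\mathbb{OP}^2$ the variety $X_\infty$ is, respectively, a smooth quadric, the variety of point--hyperplane flags, the Grassmannian of isotropic planes in the symplectic space $\cc^{2m+2}$, and the 15-dimensional variety $F_4/P_4$.

\medskip
(X2) Let $Q=Q_x:T_xX\to\cc^N$ be the second fundamental form of $X$, viewed as a quadratic map. Let $v\in T_xX$ be a unit vector: $\ip vv=1$. The corresponding geodesic and its velocity at complex time $\theta$ are
\begin{equation}\label{geod}
\begin{aligned}
\gamma(x,v,\la)&=x+\sin\theta\; v+(1-\cos\theta)\,Q(v),\\
\dot\gamma(x,v,\la)&=\cos\theta\; v+\sin\theta\; Q(v),
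\end{aligned}\qquad \la=e^{i\theta}.
\end{equation}
Indeed, this holds on $\mm$, and hence, on $X$ by analyticity. Formula (\ref{geod}) defines an algebraic action of $\cc^*\ni\la$ on the variety of unit vectors.

\medskip
(X3) The hyperbolic space dual to $\mm$ is immersed in $X$ as a totally geodesic real form, on which $\ip\cdot\cdot$ is minus the Riemannian metric. Its geodesic segment of signed length $l$ with unit initial velocity $\xi$ is given by (\ref{geod}) with $v=-i\xi$, $\la=e^{-l}$.

\medskip
If $\mm$ is a sphere or a real hyperbolic space, then $X=\{\ip xx=1\}$ and $Q(v)=-\ip vv x$. We call this the {\it quadric case}, and all the others the {\it projective case}.

\subsection{Isotropic geodesics}

Consider the smooth $(2n-1)$-dimensional variety
$$\mcn=\{(x,V)\in TX \mid \ip VV=0,\ V\neq0\}.$$
Passing to the limit in (\ref{geod}), we see that the geodesic flow on $\mcn$ is
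$$\Phi_\sigma(x,V)=\Big(x+\sigma V+\frac{\sigma^2}2Q(V),\ V+\sigma Q(V)\Big),\qquad\sigma\in\cc.$$
The acceleration $Q(V)$ is constant along its orbits. Let $\Xi=(V,Q(V))$ be the generator of this flow, and let $\Theta=(0,V)$ be the generator of the dilations of the fibers. One has
\begin{equation}\label{push}
d\Phi_\sigma(\Xi)=\Xi,\qquad d\Phi_\sigma(\Theta)=\Theta+\sigma\Xi.
\end{equation}
In the quadric case set $\mcn^0=\mcn$ and $b(x,V)=[V]$. In the projective case set $\mcn^0=\{Q(V)\neq0\}\subset\mcn$ and $b(x,V)=[Q(V)]$. Thus, $b:\mcn^0\to X_\infty$ sends an isotropic geodesic to its point at infinity.

\begin{proposition}\label{pend}
The set $\mcn^0$ is Zariski open and dense in $\mcn$, and it is invariant under the flow and the dilations. The mapping $b$ is a submersion, and $db(\Xi)=db(\Theta)=0$.
\end{proposition}

\begin{proof}
In the projective case $n\geq4$, so $\mcn$ is irreducible. If $Q$ vanished on $\mcn$, it would be divisible by $\ip VV$. Then the compact space $\mm\subset\mathbb R^N$ would be totally umbilic, that is, a sphere. This proves density. The mapping $b$ is equivariant and $G$ is transitive on $X_\infty$; hence, $b$ is a submersion. The remaining statements follow from the definitions.
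\end{proof}

\subsection{Complex chains and their function fields}

\begin{definition}\label{dchain}
A {\it complex chain} is a collection of holomorphic mappings $x_j,\nu_j,v_j:U\to\cc^N$, $0\leq j\leq k$, and $\la_j:U\to\cc^*$, $1\leq j\leq k$, defined on a domain $U\subset\cc^{2n-2}$ and satisfying the following conditions.

(C1) $x_j\in X$; the vectors $\nu_j,v_j\in T_{x_j}X$ are unit; $\ip{\nu_j}{dx_j}\equiv0$ and $\ip{\nu_j}{v_j}\not\equiv0$.

(C2) At a generic point $\rk dx_j=n-1$ and $\rk d(x_j,v_j)=2n-2$.

(C3) For $j\geq1$, setting $w_j=\dot\gamma(x_{j-1},v_{j-1},\la_j)$, one has
$$x_j=\gamma(x_{j-1},v_{j-1},\la_j),\qquad v_j=w_j-2\ip{w_j}{\nu_j}\nu_j.$$
\end{definition}

\begin{theorem}\label{tcomplex}
Suppose that in a complex chain the function $c=\la_1\cdots\la_k$ depends only on $x_0$, that is, $\rk d(x_0,c)\leq n-1$. Then $c\equiv\pm1$ in the quadric case, and $c\equiv1$ in the projective case.
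\end{theorem}

Theorem \ref{tcomplex} is proved in Sections 3 and 4. Let us fix notation for its proof.

We may replace $U$ by any smaller ball. Thus, we assume that each $x_j$ is a submersion onto a hypersurface $S_j\subset X$, on which some $n-1$ ambient coordinates $t_j^1,\dots,t_j^{n-1}$ form a chart. We also assume that $\nu_j$ is the pullback of a unit normal field of $S_j$, and that $c$ is the pullback of a function on $S_0$. Functions on $S_j$ are identified with their pullbacks.

Let $\mck$ be the field of meromorphic functions on $U$. Let $E_0\subset\mck$ be the field of all meromorphic functions on $S_0$. For $j\geq1$ let $E_j\subset\mck$ be generated over $\cc$ by the coordinates of $x_j$, $\nu_j$ and all their partial derivatives in $t_j$. Then
\begin{equation}\label{mirror}
df=\sum_{a=1}^{n-1}f_a\,dt_j^a\quad\text{with } f_a\in E_j,\qquad\text{for every } f\in E_j.
\end{equation}

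Choose a holomorphic orthonormal frame $e_1,\dots,e_n$ of $TX$ along $S_0$ with $e_n=\nu_0$, and write
\begin{equation}\label{init}
v_0=\eps^{-1}\big(e_1+q_2e_2+\dots+q_{n-1}e_{n-1}+\rho e_n\big),\qquad \rho^2=\eps^2-1-\sum q_a^2.
\end{equation}
After shrinking $U$, the functions $(\eps,t_0,q)$ are coordinates on it, by (C2). Set $D_0=\eps\,\partial/\partial\eps$, and let $D_1,\dots,D_{2n-3}$ be the partial derivatives in $t_0$ and $q$. Set
$$V_j=\eps v_j,\quad W_j=\eps w_j,\qquad F_0=E_0(q,\eps,\rho),\quad F_j=F_{j-1}E_j(\la_j)\subset\mck.$$
The field $F_j$ contains the coordinates of $x_j$ and $v_j$.

{\it Each $F_j$ is stable under all the $D_i$.} This is clear for $F_0$. Suppose that it holds for $F_{j-1}$. The equation $\ip{\nu_j}{D_ix_j}=0$ and (C3) give $D_i\la_j\in F_j$, since $\ip{\nu_j}{w_j}\not\equiv0$. Hence, $D_ix_j$ has coordinates in $F_j$, and $D_iE_j\subset F_j$ by (\ref{mirror}).

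\subsection{Valuations and derivations}

All our valuations have rank at most one, are trivial on $\cc$, and are written as absolute values. By $\mco$ and $\gm$ we denote the valuation ring and its maximal ideal. The elements of $\mco$, and the vectors with coordinates in $\mco$, are called {\it integral}. A bar denotes reduction modulo $\gm$, never complex conjugation.

The {\it Gauss extension} of a valuation on $F$ to a purely transcendental extension $F(z)$, $z=(z_\alpha)$, is defined by $|\sum f_mz^m|=\max|f_m|$. It has the same value group, and the $\bar z_\alpha$ are algebraically independent over the residue field of $F$. Recall also that a valuation trivial on a subfield is trivial on all elements algebraic over this subfield.

\begin{definition}
A derivation $D$ of a valued field is {\it bounded}, if $|Df|\leq|f|$ for all $f$. It is {\it small}, if it is bounded and $D\mco\subset\gm$.
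\end{definition}

The next proposition is standard; see \cite[chapter 6]{ADH} for more general statements.

\begin{proposition}\label{pder}
Let $D$ be a bounded (small) derivation of a discretely valued field $F$.

1) Its extension to $F(z)$ with $Dz_\alpha=0$ is bounded (small) for the Gauss valuation. The derivations $\partial/\partial z_\alpha$ are bounded.

2) Its unique extension to an algebraic extension of $F$ is bounded (small) for every extension of the valuation.
\end{proposition}

\begin{proof}
Statement 1) is clear for polynomials and follows for fractions by the Leibniz rule.

In 2) we may assume that the extension is finite. Since $D$ is continuous, we may also assume that both fields are complete. Note that a derivation is bounded if and only if it preserves $\mco$ and $D\pi\in\pi\mco$ for a uniformizer $\pi$. In residue characteristic zero the extension is obtained in two steps. First one adjoins a root $\alpha$ of a monic polynomial $P\in\mco[T]$ with $|P'(\alpha)|=1$. The new valuation ring is $\mco[\alpha]$, with the same uniformizer. Then one adjoins an element $\pi$ such that $\pi^e$ is a uniformizer, and the valuation ring becomes $\mco[\alpha,\pi]$. It remains to use the formulas
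$$D\alpha=-\frac{P^D(\alpha)}{P'(\alpha)},\qquad\frac{D\pi}\pi=\frac{D(\pi^e)}{e\,\pi^e},$$
where $P^D$ is obtained from $P$ by differentiating its coefficients.
\end{proof}

\begin{definition}
A valuation on $F_j$ is {\it tame}, if it is discrete and trivial on $E_0$, $|\eps|<1$, all the $D_i$ are bounded, and $D_0$ is small.
\end{definition}

For a tame valuation the $D_i$ induce derivations $\bar D_i$ of the residue field, and $\bar D_0=0$. For every $h\neq0$ some positive power of $h$ is a power of $\eps$ times a unit. Therefore,
\begin{equation}\label{order}
\overline{D_0h/h}=\log|h|/\log|\eps|.
\end{equation}

\begin{definition}\label{dfull}
Given a tame valuation, consider a tangent vector $(x,V)\in TX$ with coordinates in $F_j$ and $\ip VV=\eps^2$. We call it {\it full}, if it is integral, $\bar V\neq0$, and the vectors
$$\bar D_1p,\ \dots,\ \bar D_{2n-3}p,\ \Xi(p),\ \Theta(p)$$
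span the tangent space to $\mcn$ at the point $p=(\bar x,\bar V)$, over the residue field.
\end{definition}

Informally, fullness means that as $\eps\to0$ the geodesic tends to an isotropic one, and the limits fill an open set of isotropic geodesics. Fullness is preserved when a tame valuation is extended to a tame one.

\section{Algebraic dependence of a mirror on the previous ones}

\subsection{Main lemma}

The following lemma plays the role of the minimal analytic set from \cite[section 4]{Gl}.

\begin{lemma}\label{ldich}
For every $j\geq1$ one of the two following statements holds.

(a) The extension $F_j/F_{j-1}$ is finite.

(b) The function $\la_j$ is transcendental over $F_{j-1}$, and every family of elements of $E_j$ that is algebraically independent over $\cc(x_j)$ remains algebraically independent over $F_{j-1}(\la_j)$.
\end{lemma}

In its proof we use a variant of the classical theorem on separately rational functions, cf. \cite[chapter IX]{BM}.

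\begin{proposition}\label{prat}
Let a function $\varphi$ be holomorphic near a point $z\in X$. Suppose that for an open set of unit vectors $w\in T_zX$ the germ at $\mu=1$ of the function $g(w,\mu)=\varphi(\gamma(z,w,\mu))$ is rational in $\mu$ of degree at most $d$. Then $\varphi$ is algebraic over the field $\cc(X)$.
\end{proposition}

\begin{proof}
The Taylor coefficients of $g$ at $\mu=1$ are polynomials in $w$, by (\ref{geod}). Consider the equation $Ag=B$ on polynomials $A$, $B$ in $\mu$ of degree at most $d$. It is an infinite linear system on their $2d+2$ coefficients, whose matrix is polynomial in $w$. It has a non-zero solution for an open set of $w$. Hence, its maximal minors vanish on the whole irreducible quadric $\{\ip ww=1\}$, and it has a non-zero solution over the field of rational functions on this quadric. In this solution $A\neq0$. Thus, $g$ is rational in $(w,\mu)$.

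The mapping $(w,\mu)\mapsto\gamma(z,w,\mu)$ is a dominant morphism of $n$-dimensional varieties. Therefore, $g$ is algebraic over the pullback of $\cc(X)$.
\end{proof}

\subsection{Proof of Lemma \ref{ldich}}

Set $F=F_{j-1}$, $\la=\la_j$.

Case (a): $\la$ is algebraic over $F$. Then $F(\la)$ is stable under the $D_i$ and contains the coordinates of $x_j$. The vector $\nu_j$ is a unit solution in $T_{x_j}X$ of the equations $\ip{\nu_j}{D_ix_j}=0$. Hence, its coordinates lie in an at most quadratic extension $F'$ of $F(\la)$. The field $F'$ is also stable under the $D_i$. For $f\in E_j\cap F'$ the derivatives $f_a$ are the unique solution of the linear system $D_if=\sum f_aD_it_j^a$, so they lie in $F'$. Thus, $E_j\subset F'$, and statement (a) holds.

\medskip
Case (b): $\la$ is transcendental over $F$. Let $\mu$ be the coordinate on $\cc^*$, and view $F(\mu)$ as a field of meromorphic functions on $U\times\cc^*$. Restriction to the graph $\{\mu=\la(u)\}$ is an isomorphism $F(\mu)\to F(\la)$. Set
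$$\Gamma(u,\mu)=\gamma(x_{j-1}(u),v_{j-1}(u),\mu),$$
and define $\dot\Gamma$ similarly. By (C1) and (C2), at a generic point the mapping $(\Gamma,\dot\Gamma)$ is a local biholomorphism to the variety of unit vectors. In particular, $\Gamma$ has rank $n$.

Choose a basis $Y_1,\dots,Y_{n-1}$ of the vector fields annihilating $\Gamma$ that are linear combinations of the $D_i$ and $\partial/\partial\mu$ over $F(\mu)$. They preserve $F(\mu)$, and they are holomorphic at a generic point of the graph. They are tangent to the graph, since its tangent space is the kernel of the non-zero form $\ip{\nu_j}{d\Gamma}$. Hence, they restrict to derivations of $\mck$, which we denote by the same letters. These derivations preserve $F(\la)$ and commute with the above isomorphism. They annihilate $x_j$, and hence, the whole field $E_j$. Let $C\subset F(\la)$ be the subfield of elements annihilated by all the $Y_a$.

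\medskip
{\bf Claim 1.} {\it The field $C$ is algebraic over $\cc(x_j)$.}

\begin{proof}
Let $f\in F(\mu)$ be annihilated by the $Y_a$. Near a generic point $(u_0,\mu_0)$ one has $f=\varphi\circ\Gamma$, with $\varphi$ holomorphic near $z=\Gamma(u_0,\mu_0)$. Every unit vector $w\in T_zX$ close to $\dot\Gamma(u_0,\mu_0)$ has the form $(z,w)=(\Gamma,\dot\Gamma)(u,\mu_1)$ with $(u,\mu_1)$ close to $(u_0,\mu_0)$. The function $\varphi(\gamma(z,w,\mu))=f(u,\mu_1\mu)$ is rational in $\mu$, of degree bounded independently of $w$. By Proposition \ref{prat}, $f$ is algebraic over $\cc(\Gamma)$. Restricting to the graph yields the claim.
\end{proof}

{\bf Claim 2.} {\it Elements of $E_j$ that are linearly dependent over $F(\la)$ are linearly dependent over $C$.}

\begin{proof}
Take a shortest linear relation over $F(\la)$, normalized so that one coefficient equals 1. Applying $Y_a$ gives a shorter relation, which must be trivial. Hence, all the coefficients lie in $C$.
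\end{proof}

A family in $E_j$ algebraically independent over $\cc(x_j)$ is algebraically independent over $C$, by Claim 1. It is then algebraically independent over $F(\la)$, by Claim 2 applied to its monomials. Lemma \ref{ldich} is proved.

\section{Degeneration to isotropic rays: proof of Theorem \ref{tcomplex}}

In the next two subsections we fix $j\geq1$ and set $x=x_{j-1}$, $V=V_{j-1}$. Define $\sigma\in F_j\cup\{\infty\}$ by
$$\la_j=\frac{2+i\eps\sigma}{2-i\eps\sigma},\qquad\text{that is, }\ \sigma=\frac2\eps\tan\frac\theta2,\quad \la_j=e^{i\theta}.$$
For $\sigma\neq\infty$ set $\delta=1+\eps^2\sigma^2/4$. Then $\delta\neq0$, and (\ref{geod}) takes the form
\begin{equation}\label{step}
x_j=x+\delta^{-1}\Big(\sigma V+\frac{\sigma^2}2Q(V)\Big),\qquad
W_j=\delta^{-1}\big((2-\delta)V+\sigma Q(V)\big).
\end{equation}
The partial derivative of the first expression in $\sigma$ equals $\delta^{-1}W_j$. If $x$, $V$, $\sigma$ are integral, $\bar V\neq0$ and $|\eps|<1$, then
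\begin{equation}\label{red}
\bar\la_j=1,\qquad(\bar x_j,\bar W_j)=\Phi_{\bar\sigma}(\bar x,\bar V).
\end{equation}

\subsection{The vertices do not escape to infinity}

\begin{proposition}\label{ptriv}
Let $F_j$ carry a tame valuation. Suppose that there are integral elements $g_1,\dots,g_{n-1}\in E_j$ for which the matrix $(\bar D_i\bar g_a)$ has rank $n-1$. Then the valuation is trivial on $E_j$.
\end{proposition}

\begin{proof}
Suppose the contrary: there exists an $h\in E_j$ with $|h|\neq0,1$. Consider the integral matrix with the $n$ rows $(D_ig_1)_i,\dots,(D_ig_{n-1})_i$, $(D_ih/h)_i$. In its reduction the column $i=0$ vanishes except for the last entry, which is non-zero by (\ref{order}). Hence, the matrix has rank $n$. But its rank is at most $n-1$, by (\ref{mirror}). This is a contradiction.
\end{proof}

\begin{lemma}\label{lprop}
Let $F_j$ carry a tame valuation for which $(x_{j-1},V_{j-1})$ is full. Then $(x_j,V_j)$ is full, $\la_j$ is integral and $\bar\la_j=\pm1$. In the projective case $\bar\la_j=1$.
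\end{lemma}

\begin{proof}
Set $p=(\bar x,\bar V)$. First note that $p\in\mcn^0$. Only the projective case, in which $\mcn$ is irreducible, needs an argument. The vectors $\bar D_ip$ are tangent to the Zariski closure of $p$ over $\cc$. By fullness, the images of this closure under the flow and the dilations are dense in $\mcn$. Hence, it is not contained in the proper closed invariant subset $\mcn\setminus\mcn^0$.

In the quadric case the substitution $\la_j\mapsto-\la_j$ in (\ref{geod}) changes the signs of $x_j$ and $W_j$, and replaces $\sigma$ by $\sigma^*=-4/(\eps^2\sigma)$.

\medskip
{\bf Claim 1.} {\it In the projective case $\sigma$ is integral. In the quadric case $\sigma$ or $\sigma^*$ is integral.}
\medskip

Suppose the contrary. In the projective case $\sigma^{-1}\in\gm$, and we rewrite (\ref{step}) as
$$x_j=x+\frac{Q(V)/2+\sigma^{-1}V}{\sigma^{-2}+\eps^2/4};$$
this formula is also valid for $\sigma=\infty$. In the quadric case $\sigma^{-1},\eps^2\sigma\in\gm$ and $Q(V)=-\eps^2x$, so that
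$$x_j=\frac{V+(\sigma^{-1}-\eps^2\sigma/4)\,x}{\sigma^{-1}+\eps^2\sigma/4}.$$
In both formulas the denominator lies in $\gm$, while the numerator is integral with non-zero reduction. Therefore, $x_j$ is not integral, and the point $[x_j]\in\mathbb P(\cc^N)$ reduces to $b(p)\in X_\infty$.

Let $h\in E_j$ be a coordinate of $x_j$ with maximal absolute value; then $|h|>1$. The coordinates of $x_j/h$ are integral elements of $E_j$, and they reduce to affine coordinates of $b(p)$. By fullness and Proposition \ref{pend}, the vectors $\bar D_i(b(p))$ span the $(n-1)$-dimensional tangent space to $X_\infty$. By Proposition \ref{ptriv}, the valuation is trivial on $E_j$. This contradicts $|h|>1$ and proves Claim 1.

\medskip
Claim 1 and (\ref{red}) imply the statements on $\la_j$. They also show that $(x_j,W_j)$ is integral, and its reduction $p'$ equals either $\Phi_{\bar\sigma}(p)$ or $-\Phi_{\overline{\sigma^*}}(p)$. One has
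$$\bar D_i\big(\Phi_{\bar\sigma}(p)\big)=d\Phi_{\bar\sigma}(\bar D_ip)+(\bar D_i\bar\sigma)\,\Xi,$$
and in the quadric case the change of sign is an automorphism of $\mcn$ preserving $\Xi$ and $\Theta$. This together with (\ref{push}) implies that $(x_j,W_j)$ is full.

\medskip
{\bf Claim 2.} {\it The valuation is trivial on $E_j$. The vectors $\bar D_i\bar x_j$ span the hyperplane $\bar\nu_j^\perp\subset T_{\bar x_j}X$, and $\ip{\bar\nu_j}{\bar W_j}\neq0$.}
\medskip

Indeed, projecting the fullness condition to $X$, we see that the vectors $\bar D_i\bar x_j$ together with $\bar W_j$ span $T_{\bar x_j}X$. Hence, Proposition \ref{ptriv} applies to some $n-1$ coordinates of $x_j$. In particular, $\nu_j$ is integral and $\bar\nu_j$ is a unit vector. It is orthogonal to all the $\bar D_i\bar x_j$, by (C1). This implies Claim 2.

\medskip
It remains to pass from $W_j$ to $V_j=RW_j$, where $R$ is the reflection with respect to $\nu_j^\perp$. By Claim 2, $V_j$ is integral, $\bar V_j=\bar R\,\bar W_j\neq0$, and the vectors $\bar D_i\bar x_j$, $\bar V_j$ span $T_{\bar x_j}X$. Thus, we only have to obtain the vertical vectors, that is, those tangent to the fiber of the projection $\mcn\to X$.

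By fullness of $(x_j,W_j)$, every vertical vector at $p'$ has the form $\bar Dp'+\alpha\Xi+\beta\Theta$, where $\bar D$ is a linear combination of the $\bar D_i$. Its projection to $X$ vanishes: $\bar D\bar x_j+\alpha\bar W_j=0$. Taking the scalar product with $\bar\nu_j$ gives $\alpha=0$, so $\bar D\bar x_j=0$. Then $\bar D\bar\nu_j=0$, by (\ref{mirror}) and Claim 2. Hence,
$$\bar D\bar V_j+\beta\bar V_j=\bar R\,(\bar D\bar W_j+\beta\bar W_j).$$
Since $\bar R$ is a linear automorphism of the isotropic cone in $T_{\bar x_j}X$, every vertical vector at $(\bar x_j,\bar V_j)$ is obtained in this way. Lemma \ref{lprop} is proved.
\end{proof}

\subsection{Extension of the valuation to the next mirror}

\begin{lemma}\label{lext}
Every tame valuation on $F_{j-1}$ for which $(x_{j-1},V_{j-1})$ is full extends to a tame valuation on $F_j$.
\end{lemma}

\begin{proof}
In Case (a) of Lemma \ref{ldich} every extension is discrete, and it is tame by Proposition \ref{pder}.

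Consider Case (b). Let $y=(y_\alpha)$ be a transcendence basis of $E_j$ over $\cc(x_j)$; it may be empty or infinite. The family $(\sigma,y)$ is algebraically independent over $F_{j-1}$, and $F_j$ is algebraic over the field $A=F_{j-1}(\sigma,y)$. We equip $A$ with the Gauss valuation and extend it to $F_j$ in an arbitrary way. Formula (\ref{red}) holds, since $|\sigma|=1$.

\medskip
{\bf Claim 1.} {\it The valuation is discrete on $F_j$ and trivial on $E_j$, and $\ip{\bar\nu_j}{\bar W_j}\neq0$.}
\medskip

Extend the $\bar D_i$ from the residue field of $F_{j-1}$ by setting $\bar D_i\bar\sigma=0$, and apply them and $\partial/\partial\bar\sigma$ to the point $(\bar x_j,\bar W_j)$. By (\ref{red}), (\ref{push}) and fullness, the resulting vectors together with $\Theta$ span the tangent space to $\mcn$. Therefore, the point $(\bar x_j,[\bar W_j])$ has transcendence degree $2n-2$ over $\cc$. That is, $\bar x_j$ is a generic point of $X$, and the isotropic direction $[\bar W_j]$ has transcendence degree $n-2$ over $\cc(\bar x_j)$.

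It follows that the valuation is trivial on $\cc(x_j)$. It is then trivial on $\cc(x_j,y)$, by the definition of the Gauss extension, and hence, on the algebraic extension $E_j$ of the latter field. Every finite subextension of $E_j/\cc(x_j,y)$ is generated by a root of a monic polynomial with integral coefficients and unit discriminant. Hence, the extension $F_j=AE_j$ of $A$ is unramified, and its valuation is discrete.

The $\bar y_\alpha$ are algebraically independent over the residue field of $F_{j-1}(\sigma)$. Thus, $[\bar W_j]$ has transcendence degree $n-2$ also over $\cc(\bar x_j,\bar y)$, and over its algebraic extension $\bar E_j$. On the other hand, the isotropic directions orthogonal to the unit vector $\bar\nu_j$ form a quadric of dimension $n-3$ defined over $\bar E_j$, which is empty for $n=2$. So $[\bar W_j]$ does not lie on it. Claim 1 is proved.

\medskip
{\bf Claim 2.} {\it The elements $D_i\sigma$ and $D_iy_\alpha$ are integral, and they lie in $\gm$ for $i=0$.}
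\medskip

Let $D_i'$ be the derivation of $A$ that equals $D_i$ on $F_{j-1}$ and annihilates $\sigma$ and $y$. By Proposition \ref{pder}, the vector $D_i'x_j$ is integral, and its coordinates lie in $\gm$ for $i=0$. By (\ref{step}),
$$D_ix_j=D_i'x_j+(D_i\sigma)\,\delta^{-1}W_j.$$
The left-hand side is orthogonal to $\nu_j$, and hence,
$$D_i\sigma=-\delta\,\frac{\ip{\nu_j}{D_i'x_j}}{\ip{\nu_j}{W_j}}.$$
The denominator is a unit, by Claim 1. This proves the required bounds for $D_i\sigma$, and hence, for $D_ix_j$. They follow for $D_iy_\alpha$ from (\ref{mirror}), since $E_j\subset\mco$. Claim 2 is proved.

\medskip
On the field $A$ one has
$$D_i=D_i'+(D_i\sigma)\frac\partial{\partial\sigma}+\sum_\alpha(D_iy_\alpha)\frac\partial{\partial y_\alpha},$$
where the sum is finite on every element. This identity persists on $F_j$, since derivations extend uniquely to algebraic extensions. By Proposition \ref{pder}, the derivations $D_i'$, $\partial/\partial\sigma$, $\partial/\partial y_\alpha$ are bounded on $F_j$, and $D_0'$ is small. This together with Claim 2 shows that the valuation is tame.
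\end{proof}

\subsection{End of the proof of Theorem \ref{tcomplex}}

The functions $q$, $\eps$ are algebraically independent over $E_0$, since $(\eps,t_0,q)$ are coordinates. Take the $\eps$-adic valuation on $E_0(q)(\eps)$ and extend it to $F_0$. For $i\geq1$ the derivation $D_i$ acts on the coefficients of a Laurent series in $\eps$, and $D_0=\eps\,\partial/\partial\eps$. This together with Proposition \ref{pder} implies that the valuation on $F_0$ is tame.

The vector $(x_0,V_0)$ is full. Indeed, it is integral by (\ref{init}). The derivatives of $\bar x_0$ in $t_0$ span $\bar\nu_0^\perp$, and $\ip{\bar V_0}{\bar\nu_0}=\bar\rho\neq0$. The derivatives of $\bar V_0$ in $q$, together with $\bar V_0$ itself, span the tangent space to the isotropic cone.

Applying Lemmas \ref{lext} and \ref{lprop} in turn for $j=1,\dots,k$, we obtain a tame valuation on $F_k$ with $\bar\la_j=\pm1$ for all $j$. Hence, $c-s\in\gm$ for some $s\in\{1,-1\}$, and $s=1$ in the projective case. But $c-s\in E_0$, and the valuation is trivial on $E_0$. Therefore, $c=s$. Theorem \ref{tcomplex} is proved.

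\section{Applications to real billiards}

\subsection{From smooth to analytic: proof of Theorem \ref{tmain}}

In \cite[section 2]{GK} and \cite[subsection 5.2]{Gl} smooth mirrors are replaced by analytic ones by means of explicit Cartan prolongations, following Yu.G.Kudryashov. For an arbitrary number of mirrors we use instead the following form of A.Seidenberg's embedding theorem.

\begin{theorem}[\cite{Se}; see also \cite{PPR}]\label{tseid}
Let $K$ be a field with $m$ commuting derivations. Suppose that it is finitely generated, as a differential field, over a countable field $K_0\subset\cc$ on which the derivations vanish. Then $K$ embeds into the field of meromorphic functions on some domain in $\cc^m$, so that $K_0$ is fixed and the derivations become the partial derivatives.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{tmain}]
Let $Z$ be the set of focusing rays. By Lebesgue's density theorem, it suffices to show that $L\in\Lambda$ at every density point of $Z$. Choose coordinates $u=(u',u'')$ centered at such a point, where $u'$ are coordinates of $x_0\in S_0$.

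The first variation formula and the reflection law give
$$dL=(w_k,dx_k)-(v_0,dx_0),$$
where $(\cdot,\cdot)$ is the Riemannian metric. Hence, $\partial L/\partial u''=0$ on $Z$. A smooth function vanishing on $Z$ has zero Taylor series at a density point: otherwise it would be non-zero near this point on an open cone. Thus, {\it the Taylor series of $L$ depends only on $u'$}.

We now regard $\mm$ as a real form of $X$. In the compact case let $\nu_j$ be a unit normal to $S_j$, and set $\la_j=e^{il_j}$. In the hyperbolic case multiply the velocities and the unit normals by $-i$, and set $\la_j=e^{-l_j}$, see (X3). The Taylor series of $x_j$, $\nu_j$, $v_j$, $\la_j$ in $\cc[[u]]$ satisfy (C1)--(C3), and the series $c=\prod\la_j$ satisfies $\rk d(x_0,c)\leq n-1$.

All these conditions are polynomial equations and inequations on the series and their first derivatives. Their coefficients lie in a finitely generated field $K_0\subset\cc$. Let $K$ be the differential field generated by these series over $K_0$. The embedding from Theorem \ref{tseid} preserves both the equations and the inequations. Hence, on a small ball the images of the series form a complex chain satisfying the hypothesis of Theorem \ref{tcomplex}.

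By that theorem and the injectivity of the embedding, the series $c$ equals $\pm1$, and it equals 1 in the projective case. Its constant term is $e^{iL(0)}$ in the compact case and $e^{-L(0)}$ in the hyperbolic case. Therefore, $L(0)\in\Lambda$.
\end{proof}

\subsection{Application 1: sharp images, periodic orbits and Weyl's law}

Let $\Omega$ be a domain with piecewise smooth boundary in a manifold locally isometric to $\mm$, and let $S$, $S'$ be as in Theorem \ref{tneg}. Consider the segments of billiard trajectories that go from $S$ to $S'$ in positive time and are transverse to them at the endpoints. They form a second countable manifold with local coordinates $(x_0,v_0)$. Under the developing map, the segments close to a given one become rays of a system of hypersurfaces in $\mm$. Thus, countably many such systems describe all the segments.

In each of these charts the focusing rays with $L\notin\Lambda$ form a null set, by Theorem \ref{tmain}. By Fubini's theorem, for almost every $x\in S$ those of them that start at $x$ have a null set of initial directions. Fix such an $x$ and an arbitrary $y\in S'$. The derivative of the smooth mapping $v_0\mapsto x_k(x,v_0)$ vanishes almost everywhere on its level set $\{x_k=y\}$. This proves the following statement.

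\medskip
$(*)$ {\it For almost every $x\in S$ and every $y\in S'$, the directions at $x$ whose trajectories arrive at $y$, transversely to $S'$, at a positive time not lying in $\Lambda$, form a null set.}
\medskip

For a hyperbolic space $\Lambda=\{0\}$, and $(*)$ is statement 1) of Theorem \ref{tneg}.

Now take $S'=S\subset\Omega$ and $y=x$. By $(*)$ and Fubini's theorem, the transverse unit vectors based on $S$ that have a period outside $\Lambda$ form a null set. The unit tangent bundle of $\Omega$ is covered by countably many flow boxes over such sections, and periods are constant along the orbits. This proves statement 2) of Theorem \ref{tneg} and Theorem \ref{tpos}.

In a compact domain with smooth boundary, the trajectories that are somewhere tangent to the boundary, or have infinitely many reflections in finite time, form a null set, see \cite[section 1.3]{SV}. Therefore, Corollary \ref{cweyl} follows from statement 2) of Theorem \ref{tneg} and Ivrii's theorem \cite{Iv} recalled at the beginning of the paper.

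\subsection{Application 2: invisibility in hyperbolic spaces}

Let $B$ be a compact, possibly disconnected, reflecting body with piecewise smooth boundary in a hyperbolic space $\mm$. Following A.Plakhov \cite[chapter 8]{Pl}, we say that $B$ is {\it invisible} along an oriented geodesic, if the trajectory coming from infinity along this geodesic has a finite positive number of reflections and then leaves along the same oriented geodesic.

\begin{theorem}\label{tinv}
The geodesics along which $B$ is invisible form a set of measure zero.
\end{theorem}

\begin{proof}
Consider such a trajectory. Let $x_0,\dots,x_{k-1}$ be its reflection points, and let $S_0,\dots,S_{k-1}$ be small pieces of $\partial B$ around them. One has $k\geq2$, since a single reflection changes the oriented geodesic. Set $S_k=S_0$. The outgoing geodesic crosses $S_k$ transversely at $x_0$. Hence, every nearby trajectory defines a ray of the system $S_0,\dots,S_k$, where $l_k$ may be negative.

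For the invisible trajectories $x_k=x_0$. Thus, up to a null set, the corresponding rays are focusing, as in the previous subsection. They also satisfy $L>0$. Indeed, $l_1,\dots,l_{k-1}>0$, and $|l_k|$ is the distance between $x_0$ and $x_{k-1}$. Hence, $L\geq0$ by the triangle inequality. Equality would mean that the trajectory follows the incoming geodesic forward from $x_0$, which is impossible after a transverse reflection. The theorem now follows from Theorem \ref{tmain}.
\end{proof}

\section{The scope of the method}

The curvature enters the proof through Proposition \ref{pend}. The endpoints of isotropic geodesics form a variety of dimension $n-1$, which is also the dimension of a mirror. By Proposition \ref{ptriv}, a mirror cannot approach all of them. In Euclidean space the endpoints form a quadric of dimension $n-2$, which may well lie on the closure of a complexified mirror, as it does for a round sphere. Thus, our argument does not cover flat space.

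For compact $\mm$, Theorem \ref{tpos} restricts the lengths of the exceptional periodic orbits, but does not describe the mirrors that produce them. In particular, we do not know whether a smooth strictly convex domain on the sphere can have a positive measure set of periodic orbits. If it does, then almost all of them have lengths in $\pi\zz$.

\end{document}
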